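# Matrix completion with arbitrary noise: optimal error and sample size in nearly verification time

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $A=M+N$, where $M$ is an $n\times n$, $\mu$-incoherent matrix of rank $r$ and $N$ is an arbitrary fixed matrix. We give an algorithm that observes $O(\mu nr\log n)$ random entries of $A$, runs in time $\tilde O(\mu nr^2\log(1/\varepsilon))$, and recovers $M$ to Frobenius error $O(\|N\|_F)+\varepsilon\|M\|_F$, for any $\varepsilon\ge 2^{-n}$. No bound depends on the condition number. If the output may have rank $\tilde O(r)$, the factor multiplying $\|N\|_F$ can be made arbitrarily close to its optimal value $1$. This answers a question of Kelner, Li, Liu, Sidford and Tian, whose algorithm has error $r^{1.5+o(1)}\|N\|_F$ and uses $\tilde O(nr^{2+o(1)})$ samples.

## 1. Introduction

Let $A=M+N\in\mathbb R^{n_1\times n_2}$ and $n=n_1+n_2$. The matrix $M$ has rank at most $r\le\min(n_1,n_2)$. It is $\mu$-incoherent for some $\mu\ge1$: the orthogonal projections onto its column and row spaces have diagonal entries at most $\mu r/n_1$ and $\mu r/n_2$. Each entry of $A$ is revealed independently with probability $p$, and $\Omega$ is the revealed set. We assume nothing about $N$, except that it is fixed before $\Omega$ is drawn. Put
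$$\alpha=\mu r/\min(n_1,n_2).$$
Throughout, $\|\cdot\|$ is the Frobenius or Euclidean norm, and $\|\cdot\|_{\rm op}$ and $\|\cdot\|_*$ are the operator and nuclear norms. The letters $c,C$ denote positive absolute constants.

### Previous results

In the table, $\kappa$ is the condition number of $M$, $\tilde O$ hides logarithmic factors, and the first two rows take $\mu=\tilde O(1)$.

| Work | Samples | Time | Error |
|---|---|---|---|
| Candès–Plan [2] | $\tilde O(nr)$ | semidefinite program | $O(\sqrt n)\,\lVert N\rVert$ |
| Kelner et al. [3] | $\tilde O(nr^{2+o(1)})$ | $\tilde O(nr^{3+o(1)})$ | $r^{1.5+o(1)}\lVert N\rVert$ |
| Cai–Lu–You [4] | $O(\mu nr\log n\log(n\kappa))$ | $\tilde O(\mu nr^2)$ | exact for $N=0$ |
| Hariri [5]; also [6] | $O(\mu nr\log n)$ | semidefinite program | exact for $N=0$ |
| **This paper** | $O(\mu nr\log n)$ | $\tilde O(\mu nr^2)$ | $O(\lVert N\rVert)$ |

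A Gauss–Newton variant in [4] uses $O(\mu nr\log n\log(2\mu r\kappa))$ samples. The bound of [5, 6] matches the Candès–Tao lower bound [7]. Other noisy guarantees, such as [8, 9], need further assumptions on the size or structure of the noise.

Kelner et al. [3, §1] raise the problem of achieving error $O(\|N\|)$ with no further assumptions. They note that they know of no information-theoretic barrier to it. We solve this problem with the optimal number of samples.

### New results

**Theorem 1.** Let $2^{-n}\le\varepsilon\le1/2$ and $0<\eta\le1$. There is a randomized algorithm, given the observations and $p,r,\mu,\varepsilon,\eta$, for which each of the following holds with probability at least $1-n^{-3}$.

**(a)** If $p\ge C\alpha\log n$, it outputs $\bar X$ of rank at most $r$ with
$$\|\bar X-M\|\le C\|N\|+\varepsilon\|M\|.$$

**(b)** If $p\ge C\eta^{-9}\alpha\log n$, it outputs $\hat X$ of rank $O(r(\eta^{-1}\log n)^C)$ with
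$$\|\hat X-M\|^2+\|\hat X-A\|^2\le(1+\eta)\|N\|^2+\varepsilon^2\|M\|^2 .$$

The outputs are in factored form. The running time is $O((|\Omega|+nr)\,r\log(1/\varepsilon)\log^Cn)$, multiplied by $\eta^{-C}$ in (b).

For moderate accuracy, the factor $\log n$ is not needed.

**Theorem 2.** Let $0<\varepsilon\le 1/2$ and $p\ge C\alpha\log(1/\varepsilon)$. Then the conclusion and running time of Theorem 1(a) can be achieved with probability at least $0.9$.

The algorithm does not need to know $\|N\|$. Up to logarithms, its running time is the time $|\Omega|r$ used to check a rank-$r$ factorization against the data. Even for $N=0$, Theorem 1 removes a logarithm and the dependence on $\kappa$ from the best sample bound for a fast algorithm. The earlier $O(n)$-sample result [10] has additional polynomial factors in $r,\mu,\kappa$, which Theorem 2 avoids.

We count exact real operations and Gaussian draws, and charge $O(nk^2)$ for the SVD of a dense $n\times k$ matrix. We never take the SVD of a large sparse matrix. The constants and the exponent of $\eta$ are not optimized, and the power of $\log n$ in our running time is larger than in [4].

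**Optimality.** The instances $(M,N)=\pm(M_0,-M_0)$ give identical data. So no algorithm can guarantee error less than $\|N\|$.

For the sample size we use the missed-row example of [7]. Let $n_1=n_2$, $N=0$, and let $1/\alpha$ be an integer. Let $M$ have $r$ diagonal blocks of side $1/\alpha$, in which each row is constant and equal to an independent random sign. If $p\le\min\{1/2,(\alpha/2)\log(1/\varepsilon)\}$, each such row is independently unobserved within its block with probability $(1-p)^{1/\alpha}\ge\varepsilon$. Its sign is then guessed wrongly with probability $1/2$. When $\varepsilon n_1/\mu$ is large, the relative squared error is therefore at least $\varepsilon/4$ with probability close to one. For $\varepsilon<1/4$ this exceeds $\varepsilon^2$, so Theorem 2 is optimal in this range.

### Method

Our method shares some features with the AltGD-Min principle of Nayer and Vaswani [1], developed for column-wise sensing. They alternate a gradient step on fresh samples with a minimization that decouples into small independent problems and keeps the iterate incoherent. They measure progress in Frobenius norm, and they truncate the data before using spectral information.

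We also take gradient steps on fresh samples, and combine them with three ingredients.

1. Our decoupled step is a row-wise constrained least-squares problem. It restores incoherence at a constant-factor cost, whatever the condition number (§2).
2. We truncate adaptively, at every spectral scale of every gradient. Then $O(\mu nr)$ samples reduce the expected error by a constant factor, down to the noise level (§§3–5).
3. A small random perturbation makes the iterate nearly independent of the samples that produced it. The same $O(\log n)$ batches can then be reused (§6).

Several ideas are borrowed. Splitting a gradient into a Frobenius-small part and a spectrally small part is as in [3]. The use of the $\infty\to2$ norm follows [11]. Trace-power potentials appear in robust filtering [12], and Lemma 6 is a weak-regularity argument in the style of [13]. Perturbing in order to reuse randomness goes back to Saks and Zhou [14], and the metric median is as in [15].

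### Conventions

A matrix is **$\beta$-flat** if the projections onto its column and row spaces have diagonal entries at most $\beta$. Equivalently, $\|x\|_\infty\le\sqrt\beta\|x\|$ for all $x$ in either space. Thus $M$ is $\alpha$-flat. A matrix is **admissible** if it is $16\alpha$-flat and has rank at most $r$.

Since $\alpha\ge1/n$ and $p\le1$, the hypotheses of both theorems let us assume that $n$ exceeds any given absolute constant.

From $\Omega$ we can generate independent Bernoulli batches with any rates $q_i$ satisfying $\sum q_i\le p$. To do so, thin $\Omega$ to rate $1-\prod(1-q_i)$. Then give each surviving entry a membership pattern drawn from the product law conditioned on being nonempty.

## 2. The decoupled step

**Lemma 3.** Given a factored matrix $X$ of rank $k$, one can compute in time $O(nk^2)$ an admissible matrix $\operatorname{Round}(X)$ with
$$\|\operatorname{Round}(X)-M\|\le72\|X-M\|.$$

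*Proof.* We first describe a one-sided operation. Let $X=U\Sigma V^\top$ be a compact SVD, with $\sigma_1\ge\sigma_2\ge\cdots$. In each row $u$ of $U$, find the first $m$ with $u_1^2+\dots+u_m^2>4\alpha$, and set $u_m,u_{m+1},\dots$ to zero. If there is no such $m$, leave the row unchanged. Call the result $\tilde U$, and let $F=U-\tilde U$. Let $\Pi$ be the spectral projection of $F^\top F$ for the interval $[0,1/4]$, and put
$$X'=\tilde U\Pi\Sigma V^\top .$$

Every vector in the column space of $X'$ has the form $x=\tilde Uz$ with $z=\Pi z$. Then $\|x\|\ge\|z\|-\|Fz\|\ge\|z\|/2$. Hence $\|x\|_\infty\le2\sqrt\alpha\|z\|\le4\sqrt\alpha\|x\|$.

Let $P_*$ project onto the column space of $M$. Consider a truncated row $u$, and let $y$ be the corresponding row of $P_*U$, so that $\|y\|\le\sqrt\alpha$. The first $m$ coordinates show that $\|(u-y)\Sigma\|\ge\sigma_m\sqrt\alpha$. Therefore the removed part $u_{\ge m}$ satisfies
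$$\|u_{\ge m}\Sigma\|\le\|(u-y)\Sigma\|+\sigma_m\|y\|\le2\|(u-y)\Sigma\|.$$
Summing squares over rows gives $\|F\Sigma\|\le2\|(I-P_*)X\|\le2\|X-M\|$.

Now $X-X'=U(I-\Pi)\Sigma V^\top+F\Pi\Sigma V^\top$. The matrices $F\Pi$ and $F(I-\Pi)$ have orthogonal ranges, so
$$\|X-X'\|\le2\|F(I-\Pi)\Sigma\|+\|F\Pi\Sigma\|\le\sqrt5\,\|F\Sigma\|.$$
Thus $\|X'-M\|\le6\|X-M\|$. Also, the row space of $X'$ lies in that of $X$.

To define Round, first take a best rank-$r$ approximation, which at most doubles the distance to $M$. Then apply the one-sided operation, and apply it again to the transpose. The total factor is $2\cdot6\cdot6$. ∎

## 3. A norm for the sampling error

For arbitrary $N$, the sampling error can have a very large operator norm. We use a different norm. Define
$$\rho(F)=\max_{x_i\in\{\pm1\}}\|F^\top x\|,\qquad \nu(E)=\min_{E=E_1+E_2}\big(\rho(E_1)+\rho(E_2^\top)\big).$$
The norm $\nu$ is invariant under transposition and does not increase under padding with zeros.

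**Lemma 4.**

(a) If $E$ has independent mean-zero entries, then $\mathbb E\,\nu(E)^2\le C\,\mathbb E\|E\|^2$.

(b) Let $B=\sum_l\sigma_lu_lv_l^\top$, where $\sum_lu_l(i)^2\le\beta$ and $\sum_lv_l(j)^2\le\beta$ for all $i,j$. Then for every $E$,
$$|\langle E,B\rangle|\le2\sqrt\beta\,\nu(E)\Big(\sum_l\sigma_l^2(\|u_l\|^2+\|v_l\|^2)\Big)^{1/2}.$$

*Proof.* (a) Symmetrization and Jensen's inequality give $\mathbb E\nu(E)^2\le2\pi\,\mathbb E\nu(g\circ E)^2$. Here $g$ is an independent standard Gaussian matrix and $\circ$ is the entrywise product.

Condition on $E$, and let $d_i$ and $d'_j$ be its squared row and column norms. Let $F$ keep the entries of $g\circ E$ with $d_i\ge d'_j$. For $l\in\mathbb Z$ put
$$I_l=\{i:d_i\ge2^l\},\qquad J_l=\{j:2^l\le d'_j<2^{l+1}\}.$$
The columns of $F$ indexed by $J_l$ are supported on $I_l$. For $x\in\{\pm1\}^{I_l}$, let $Q_x=\sum_{j\in J_l}(F^\top x)_j^2$. This is a sum of squares of independent centered Gaussians of variance at most $2^{l+1}$. Hence $\mathbb E\exp(Q_x/2^{l+3})\le2^{|J_l|/2}$. Summing over $x$ and using Jensen's inequality,
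$$\mathbb E\max_xQ_x\le2^{l+3}(|I_l|+|J_l|).$$
We have $\sum_l2^l|I_l|\le2\|E\|^2$ and $\sum_l2^l|J_l|\le\|E\|^2$. Summing over $l$ gives $\mathbb E\rho(F)^2\le24\|E\|^2$. The same argument applies to $(g\circ E-F)^\top$.

(b) We use the $\pi/2$ theorem [16]: if $Q,G\succeq0$ and all $G_{ii}\le1$, then $\langle Q,G\rangle\le\frac\pi2\max_{x_i=\pm1}x^\top Qx$. It gives
$$\sum_l\|E_1^\top u_l\|^2=\Big\langle E_1E_1^\top,\sum_lu_lu_l^\top\Big\rangle\le\tfrac\pi2\beta\rho(E_1)^2.$$
By Cauchy–Schwarz, $|\langle E_1,B\rangle|\le2\sqrt\beta\,\rho(E_1)(\sum_l\sigma_l^2\|v_l\|^2)^{1/2}$. The term $E_2$ is symmetric. ∎

## 4. Fast denoising by adaptive truncation

### 4.1 The procedure Peel

The input is a symmetric $n\times n$ matrix $Y$, an integer $1\le s\le n$, and a number $\beta\ge1/n$. The procedure repeatedly subtracts a small multiple of the top spectral part of $Y$. Each coordinate is charged for its share of the update, and is removed once its charge reaches $\beta$.

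Set $a=\lceil\log_2(4n)\rceil$, $c_0=10^{-4}$ and $k=\lceil Ca^2(s+\log n)\rceil$. Start with $Y_0=Y$, active set $I_0=[n]$, and charges $\ell_i=0$. Let $H_t$ be $Y_t$ with all entries outside $I_t\times I_t$ set to zero. Step $t=0,1,\dots$ uses fresh $n\times k$ matrices $G,G'$ with independent $\mathcal N(0,1/k)$ entries.

1. Put $\tau_t=(2\|H_t^{a^2}G'\|^2)^{1/(2a^2)}$. If $\tau_t=0$, stop. Otherwise let $K=H_t/\tau_t$.
2. Compute $L=K^aG$ and $R=KL$, with rows $L_i$ and $R_i$. Put $w_i=\|L_i\|^2$ and $w=\sum_iw_i$.
3. Let $w_*$ be the largest number with $\sum_{i:w_i\ge w_*}w_i\ge c_0w$. Put
$$h=\min\{c_0,\ s/w,\ \beta/w_*\},\qquad m_t=hw.$$
4. Obtain $L',R'$ from $L,R$ by zeroing the rows with $hw_i>\beta$. Put
$$B_t=\tfrac12h\tau_t(L'R'^\top+R'L'^\top),\qquad Y_{t+1}=Y_t-B_t.$$
5. Add $\min(hw_i,\beta)$ to each $\ell_i$, and put $I_{t+1}=\{i:\ell_i<\beta\}$.

Stop also when $\sum_tm_t\ge s$, or after $\lceil Ca^2\rceil$ steps. Let $T$ be the number of completed steps, and return $B=\sum_{t<T}B_t$.

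We need two standard Gaussian estimates.

- **(G1)** For fixed $x$, we have $\frac12\|x\|^2\le\|G^\top x\|^2\le2\|x\|^2$, except with probability $2e^{-ck}$.
- **(G2)** [17] Let $F$ be a fixed symmetric matrix with $\|F\|_{\rm op}\le1$, and put $z=(\|F\|^2+\log n)/k$. Then $\|F(GG^\top-I)F\|_{\rm op}\le C(\sqrt z+z)$, except with probability $n^{-21}$.

Call a step *successful* if (G1) holds for $G'$ with every row of $H_t^{a^2}$, (G1) holds for $G$ with every row of $K^a$ and $K^{a+1}$, and (G2) holds for $F=K^a$. Given the past, a step fails with probability at most $n^{-20}$.

From now on we analyze an **idealized algorithm** in which the sketches of each step are drawn conditionally on success. The complete algorithm performs at most $n^3$ such steps. So the real and idealized algorithms can be coupled to agree except with probability $n^{-17}$.

**Lemma 5.** Let $B=\operatorname{Peel}(Y)$ and $\Gamma=\|Y\|^2-\|Y-B\|^2$. Then $\Gamma\ge0$, and the following hold.

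(i) For every $E$, $\ |\langle E,B\rangle|\le C\sqrt{\beta\Gamma}\,\nu(E)$.

(ii) Let $Z$ be symmetric, $\beta$-flat and of rank at most $s$, and let $0<\gamma\le1$. There is a matrix $Z'$ such that
$$\|Z-Z'\|\le C\sqrt\Gamma/\gamma,\qquad \langle Y-B,Z'\rangle\le C(\gamma\|Z\|^2+\Gamma/\gamma),$$
and $|\langle E,Z'\rangle|\le C\sqrt\beta\,\nu(E)\|Z\|$ for every $E$.

*Proof.* **Basic estimates.** By (G1) and $4n\le2^a$, we have $\frac12\le\|K\|_{\rm op}^{2a}\le1$. The power mean inequality then gives
$$\operatorname{tr}K^{2a+2}\ge(\operatorname{tr}K^{2a}/n)^{1/a}\operatorname{tr}K^{2a}\ge\tfrac12\operatorname{tr}K^{2a}.$$
Using (G1) and $K^{2a+2}\preceq K^{2a}$, we obtain
$$w\ge\tfrac14,\qquad\|R_i\|^2\le4w_i,\qquad w/8\le\|R\|^2\le\|L\|^2=w.\tag{1}$$
Since $h\le1$ and $h\|K^a\|^2\le2hw\le2s$, (G2) gives
$$h\|LL^\top-K^{2a}\|_{\rm op}\le\zeta/a.\tag{2}$$
The constant $\zeta$ can be made as small as we like by increasing the constant in $k$.

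**Gain per step.** The zeroed rows have $w_i>w_*$, so their total weight is less than $c_0w$. By (1),
$$\langle KL',R'\rangle\ge\|R\|^2-3\sqrt{c_0}\,w\ge w/16.$$
Since $B_t$ is supported on $I_t\times I_t$,
$$\langle Y_t,B_t\rangle=h\tau_t^2\langle KL',R'\rangle\ge\tau_t^2m_t/16.$$
By (2), $h\|L\|_{\rm op}^2\le c_0+\zeta\le1/16$. Hence $\|B_t\|^2\le h^2\tau_t^2\|L\|_{\rm op}^2\|R\|^2\le\tau_t^2m_t/16$. Consequently
$$\|Y_t\|^2-\|Y_{t+1}\|^2\ge\tau_t^2m_t/16,\qquad \sum_t\tau_t^2m_t\le16\Gamma.\tag{3}$$
Also $\|B_t\|_*\le h\tau_t\|L\|\|R\|\le\tau_tm_t$.

**Proof of (i).** Inactive coordinates have $w_i=0$, so every final charge is at most $2\beta$. Summed over all steps, $h\|L'_i\|^2$ is therefore at most $2\beta$, and $h\|R'_i\|^2$ is at most $8\beta$. Apply Lemma 4(b) to each of the two halves of $B$, using the columns of $\sqrt hL'$ and $\sqrt hR'$ with coefficients $\tau_t$. Then (3) gives (i).

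**A decreasing potential.** Write $\|H\|_{2a}=(\operatorname{tr}H^{2a})^{1/(2a)}$, and set
$$\theta_t=\big(\|H_t\|_{\rm op}\|H_t\|_{2a}\big)^{1/2}.$$
Then $\|H_t\|_{\rm op}\le\theta_t$, and $\theta_t\le2\tau_t$ for $t<T$. We claim that
$$\|H_{t+1}\|_{\rm op}\le2\|H_t\|_{\rm op},\qquad\text{and}\qquad\theta_{t+1}\le(1-c/a)\theta_t\ \text{ if }h\ne s/w.\tag{4}$$
Note that $h=s/w$ can occur only in the last step.

Let $K'=K-hK^{2a+1}$, and let $K^\circ$ be its restriction to $I_{t+1}\times I_{t+1}$. Every zeroed row is removed from the active set, and $LR^\top=LL^\top K$. So (2) gives
$$\|H_{t+1}/\tau_t-K^\circ\|_{\rm op}\le\zeta/a.\tag{5}$$
Passing from $K$ to $K'$ replaces each eigenvalue $\lambda$ by $\lambda(1-h\lambda^{2a})$. Thus $K'^{2a}\preceq K^{2a}$ and $\|K^\circ\|_{\rm op}\le\|K'\|_{\rm op}\le\|K\|_{\rm op}$.

For unit vectors $v$, Jensen's inequality gives $(v^\top K'v)^{2a}\le v^\top K'^{2a}v$. Sum this over an orthonormal eigenbasis of $K^\circ$ in $\mathbb R^{I_{t+1}}$ to get
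$$\operatorname{tr}(K^\circ)^{2a}\le\sum_{i\in I_{t+1}}(K^{2a})_{ii}.$$
So neither norm increases from $K$ to $K^\circ$. If $h\neq s/w$, one of them decreases by a factor $1-c/a$:

- If $h=\beta/w_*$, every $i$ with $w_i\ge w_*$ is removed. By (G1), these indices carry at least a fraction $c_0/4$ of $\operatorname{tr}K^{2a}$.
- If $h=c_0$, eigenvalues with $\lambda^{2a}\ge1/4$ are multiplied by at most $1-c_0/4$. All other eigenvalues satisfy $|\lambda|\le2^{-1/(2a)}\|K\|_{\rm op}$.

The error in (5) changes either norm by at most $2\zeta/a$, and both norms of $K$ are at least $1/2$. Taking $\zeta$ small proves (4).

**The final active block.** We next show that
$$s\|H_T\|_{\rm op}^2\le C\Gamma.\tag{6}$$
If the procedure stops with $\tau_T=0$, then $H_T=0$. If it stops with $\sum m_t\ge s$, then (3) and (4) give $\Gamma\ge cs\theta_{T-1}^2$, and (6) follows.

Otherwise it reaches the step limit, and $\theta_T\le\theta_0/n$ by (4). Since $m_0\ge\min(c_0/4,s,\beta)\ge c/n$, we get $\Gamma\ge c\theta_0^2/n\ge cs\theta_T^2$.

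**Structure of the residual.** For $j\in\mathbb Z$, let *epoch $j$* consist of the steps $t<T$ with $2^{j-1}<\theta_t\le2^j$. By (4), each epoch is an interval of steps. Put $y_i=2^j$ if coordinate $i$ is removed in epoch $j$, and $y_i=0$ if $i\in I_T$.

A removed coordinate has received charge at least $\beta$, all of it in steps with $\tau_t\ge y_i/4$. Step $t$ hands out total charge at most $m_t$. Hence
$$\beta\sum_iy_i^2\le16\sum_t\tau_t^2m_t\le C\Gamma.\tag{7}$$

For a nonempty epoch $j$, let $H^{(j)}$ be the matrix $H_t$ at its start, and let $B^{(j)}$ be the sum of its updates. Let $\Lambda_j=\{(i,i'):\max(y_i,y_{i'})=2^j\}$. The pairs in $\Lambda_j$ are active at the start of epoch $j$, and no later epoch changes them. Therefore $Y-B=\tilde H-\tilde B$, where
$$\tilde H=H_T+\sum_jH^{(j)}|_{\Lambda_j},\qquad\tilde B=\sum_jB^{(j)}|_{\Lambda_j}.$$

By (3), the gain $2\langle H^{(j)},B^{(j)}\rangle-\|B^{(j)}\|^2$ over an epoch is nonnegative. Thus
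$$\|B^{(j)}\|^2\le2^{j+1}\|B^{(j)}\|_*\le8\sum_{t\in\text{epoch }j}\tau_t^2m_t.$$
The sets $\Lambda_j$ are disjoint, so $\|\tilde B\|^2\le C\Gamma$.

The matrix $H^{(j)}|_{\Lambda_j}$ is $H^{(j)}$ minus one of its principal submatrices. Its operator norm is therefore at most $2^{j+1}$. Suppose $\|x\|\le1$ and $x$ is supported on $\{i:y_i\le y\}$. Only epochs with $2^j\le y$ contribute to $x^\top\tilde Hx$, so
$$|x^\top\tilde Hx|\le4y+\|H_T\|_{\rm op}.\tag{8}$$

**Proof of (ii).** Write $Z=\sum_l\lambda_lz_lz_l^\top$, with orthonormal $z_l$ and nonzero $\lambda_l$. Flatness gives $\sum_lz_l(i)^2\le\beta$. Let $z'_l$ be $z_l$ restricted to $\{i:y_i\le\gamma|\lambda_l|\}$, and put $Z'=\sum_l\lambda_lz'_lz_l'^\top$. The bound on $\langle E,Z'\rangle$ is Lemma 4(b).

Let $F=\sum_l\lambda_l(z_l-z_l')z_l^\top$. Whenever $y_i\ge y_{i'}$, we have $(Z-Z')_{ii'}=F_{ii'}$. By symmetry and (7),
$$\|Z-Z'\|^2\le2\|F\|^2=2\sum_i\sum_{l:\gamma|\lambda_l|<y_i}\lambda_l^2z_l(i)^2\le\frac{2\beta}{\gamma^2}\sum_iy_i^2\le\frac{C\Gamma}{\gamma^2}.$$
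Finally, (8) gives
$$\langle Y-B,Z'\rangle\le4\gamma\|Z\|^2+\sqrt s\,\|H_T\|_{\rm op}\|Z\|+\|\tilde B\|\|Z'\|.$$
By (6), the last two terms total at most $C\sqrt\Gamma\|Z\|+C\Gamma/\gamma$. The inequality $\sqrt\Gamma\|Z\|\le\gamma\|Z\|^2+\Gamma/\gamma$ finishes the proof. ∎

### 4.2 The denoiser

**Lemma 6.** Let $Y\in\mathbb R^{n_1\times n_2}$, $\beta\ge1/n$ and $0<\gamma\le1$. With $\lceil\gamma^{-4}\rceil$ calls to Peel, one can compute $S=\operatorname{Denoise}(Y)$ with the following property. For every decomposition $Y=W+E$ and every $\beta$-flat $Z$ of rank at most $r$,
$$\langle W-S,Z-S\rangle\le C\gamma\,\omega^2,\qquad\text{where }\ \omega^2=\|W\|^2+\|Z\|^2+\gamma^{-6}\beta\,\nu(E)^2 .$$

*Proof.* First suppose that all the matrices are symmetric and $n\times n$, and that $\operatorname{rank}Z\le s=2r$.

Put $f(S)=\|S\|^2-2\langle Y,S\rangle$, $J=\lceil\gamma^{-4}\rceil$ and $S_0=0$. For $j=1,\dots,J$, let $B^j=\operatorname{Peel}(Y-S_{j-1})$, and let $S_j$ minimize $f$ on the segment from $0$ to $S_{j-1}+B^j$. The decrease $\delta_j=f(S_{j-1})-f(S_j)$ is at least the gain $\Gamma_j\ge0$ of this call. Choose $j$ minimizing $\delta_j$, and return $S=S_{j-1}+B^j$.

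Let $\delta=\sum_i\delta_i=-f(S_J)$. Both $S$ and $S_J$ are combinations of the $B^i$ with coefficients in $[0,1]$. Since $\sqrt\beta\,\nu(E)\le\gamma^3\omega$, Lemma 5(i) gives
$$|\langle E,S\rangle|,\ |\langle E,S_J\rangle|\le C\gamma^3\omega\sqrt{J\delta}\le C\gamma\omega\sqrt\delta .$$
Therefore
$$\delta=2\langle W,S_J\rangle-\|S_J\|^2+2\langle E,S_J\rangle\le\|W\|^2+C\gamma\omega\sqrt\delta,$$
and so $\delta\le C\omega^2$. It follows that
$$|\langle E,S\rangle|\le C\gamma\omega^2,\qquad\Gamma_j\le\delta_j\le C\gamma^4\omega^2.$$
Since $f(S)\le0$, we have $\|S\|^2\le2\|W\|\|S\|+C\gamma\omega^2$, and hence $\|S\|\le C\omega$.

Lemma 5(ii), applied to call $j$, gives $Z'$ with
$$\|Z-Z'\|\le C\gamma\omega,\qquad\langle Y-S,Z'\rangle\le C\gamma\omega^2,\qquad|\langle E,Z'\rangle|\le C\gamma\omega^2.$$
The choice of $S_j$ gives
$$\delta_j\ge f(S)-f((1-\gamma)S)=-2\gamma\langle Y-S,S\rangle-\gamma^2\|S\|^2,$$
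so $-\langle Y-S,S\rangle\le C\gamma\omega^2$. Combining these bounds,
$$\langle W-S,Z-S\rangle=\langle W-S,Z-Z'\rangle+\langle Y-S,Z'-S\rangle-\langle E,Z'-S\rangle\le C\gamma\omega^2.$$

For rectangular matrices, apply this to the dilation $Y^\sharp=\begin{pmatrix}0&Y\\Y^\top&0\end{pmatrix}$, and return the upper right block $S_{12}$. The dilation $Z^\sharp$ is $\beta$-flat of rank at most $2r$, and $\nu(E^\sharp)\le2\nu(E)$. The claim follows from
$$\langle W^\sharp-S,Z^\sharp-S\rangle=2\langle W-S_{12},Z-S_{12}\rangle+\|S_{11}\|^2+\|S_{22}\|^2.\qquad∎$$

## 5. One gradient step

Let $X$ be admissible, and let $P,Q$ project onto its column and row spaces. Define complementary orthogonal projections on matrices by
$$\mathcal P^\perp F=(I-P)F(I-Q),\qquad\mathcal PF=F-\mathcal P^\perp F.$$
Take a batch $\Omega'$ of rate $q=\gamma^{-8}\alpha$. Using Denoise with parameters $\gamma$ and $\beta=25\alpha/\gamma^2$, set
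$$Y=q^{-1}(A-X)|_{\Omega'},\qquad \operatorname{Update}_\gamma(X)=X+\mathcal PY+\mathcal P^\perp\operatorname{Denoise}(\mathcal P^\perp Y).$$

We measure error by
$$\psi(F)=\max\{0,\langle A-F,M-F\rangle\}.$$
This function is convex, and
$$\|F-M\|^2+\|F-A\|^2\le\|N\|^2+2\psi(F).\tag{9}$$

**Proposition 7.** For every fixed admissible $X$,
$$\mathbb E\,\psi(\operatorname{Update}_\gamma(X))\le C\gamma\,(\|X-M\|^2+\|N\|^2).$$

*Proof.* Let $D=M-X$. We first show that $\mathcal P^\perp D=(I-P)M(I-Q)$ is close to a flat matrix.

Diagonalize the quadratic form $x\mapsto\|(I-P)x\|^2$ on the column space of $M$. Let $P_1$ project onto the span of the eigenvectors with eigenvalue greater than $\gamma^2$, and $P_0$ onto the span of the others. Define $Q_1,Q_0$ in the same way on the row space. Put
$$Z=(I-P)P_1MQ_1(I-Q).$$
For $x$ in the range of $P_1$,
$$\|(I-P)x\|_\infty\le\|x\|_\infty+\|Px\|_\infty\le5\sqrt\alpha\|x\|\le\sqrt\beta\,\|(I-P)x\|.$$
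The same holds on the row side. So $Z$ is $\beta$-flat, and it has rank at most $r$.

We have $M-P_1MQ_1=P_0M+P_1MQ_0$. The operator norms of $(I-P)P_0$ and $Q_0(I-Q)$ are at most $\gamma$. Since $P_0(I-P)P_1=0$, we also have $\|(I-P)P_1M\|\le\|(I-P)M\|$. Hence
$$\|\mathcal P^\perp D-Z\|\le\gamma\|M(I-Q)\|+\gamma\|(I-P)M\|\le2\gamma\|D\|.\tag{10}$$

Next write $Y=D+N+E$. The entries of $E$ are independent and centered, with $\mathbb E\|E\|^2\le\|D+N\|^2/q$. Since $\|\mathcal P(e_ie_j^\top)\|^2\le P_{ii}+Q_{jj}\le32\alpha$, we have $\mathbb E\|\mathcal PE\|^2\le32\alpha\,\mathbb E\|E\|^2$. Define
$$\xi^2=\|D\|^2+\|N\|^2+\gamma^{-2}\|\mathcal PE\|^2+\gamma^{-6}\beta\,\nu(E)^2.$$
Lemma 4(a) and the choice of $q$ give $\mathbb E\xi^2\le C(\|D\|^2+\|N\|^2)$.

Put $W_0=\mathcal P^\perp(D+N)$ and $W=W_0-\mathcal PE$, so that $\mathcal P^\perp Y=W+E$. Let $S$ be the output of Denoise, and let $S'=\mathcal P^\perp S$. Then
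$$\langle W-S,Z-S\rangle=\langle W_0-S',Z-S'\rangle+\langle\mathcal PE+\mathcal PS,\mathcal PS\rangle.$$
The last term is at least $-\|\mathcal PE\|^2/4$. So Lemma 6 gives
$$\langle W_0-S',Z-S'\rangle\le C\gamma\xi^2.\tag{11}$$
Since $\|W_0-Z\|\le C\xi$, this also gives $\|W_0-S'\|^2\le C\gamma\xi^2+C\xi\|W_0-S'\|$. Thus $\|W_0-S'\|\le C\xi$.

For $F=\operatorname{Update}_\gamma(X)$ we have
$$A-F=(W_0-S')-\mathcal PE,\qquad M-F=(\mathcal P^\perp D-S')-\mathcal P(N+E).$$
By orthogonality, (10), (11) and $\|\mathcal PE\|\le\gamma\xi$,
$$\langle A-F,M-F\rangle=\langle W_0-S',\mathcal P^\perp D-S'\rangle+\langle\mathcal PE,\mathcal P(N+E)\rangle\le C\gamma\xi^2.$$
Taking expectations completes the proof. ∎

Fix a small absolute constant $\gamma_0$, and define
$$\operatorname{Step}(X)=\operatorname{Round}(\operatorname{Update}_{\gamma_0}(X)).$$
Step uses one batch of rate $O(\alpha)$ and returns an admissible matrix. By Lemma 3, (9) and Proposition 7, there is an absolute constant $C_1\ge1$ with
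$$\mathbb E\|\operatorname{Step}(X)-M\|^2\le2^{-6}\|X-M\|^2+C_1\|N\|^2.\tag{12}$$

**Cost.** Write $\Lambda=\gamma^{-1}\log n$. Every matrix $H_t$ inside Update is a principal restriction of the sum of two matrices. One has $O(|\Omega'|)$ nonzero entries, and the other is factored with rank $r\Lambda^{O(1)}$. Update multiplies such matrices by $r\Lambda^{O(1)}$ vectors in total. Its other operations are inner products and thin factorizations of matrices of the same form. So it costs $(|\Omega'|+nr)\,r\Lambda^{O(1)}$, and its output has rank $r\Lambda^{O(1)}$. The same time bound covers Round.

**Proof of Theorem 2.** Start from $X_0=0$, and apply Step on $m=\lceil\log_2(1/\varepsilon)\rceil+1$ independent batches. By (12),
$$\mathbb E\|X_m-M\|^2\le2^{-6}\varepsilon^2\|M\|^2+2C_1\|N\|^2.$$
Markov's inequality gives the claimed error with probability at least $1-2^{-6}$. Passing to the real algorithm loses at most $n^{-17}$. ∎

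## 6. High probability and sample reuse

### 6.1 Cycles

The **core** of a list of matrices is a smallest closed ball that is centered at a member of the list and contains more than half of the list. Suppose more than half of the list lies within distance $d$ of $M$. Then the core has radius at most $2d$ and contains one of those members. So the whole core lies within $5d$ of $M$.

Let $m=\lceil71\log_2n\rceil$. Given an admissible $X_0$ and $m$ independent batches, compute $X_{t+1}=\operatorname{Step}(X_t)$, using one batch per step. Let $\operatorname{Cycle}(X_0)$ be the center of the core of $X_0,\dots,X_{m-1}$. It is admissible.

**Lemma 8.** Let $\Delta>0$ satisfy $\Delta\ge\|N\|$. Let $X_0$ be independent of the batches, with $\|X_0-M\|\le n^{30}\Delta$. Then $\|\operatorname{Cycle}(X_0)-M\|\le C\Delta$ with probability at least $1-n^{-10}$.

*Proof.* Condition on $X_0$, and put $\Phi_t=\|X_t-M\|^2+C_1\Delta^2$. Call $t$ *bad* if $\|X_t-M\|^2>2^7C_1\Delta^2$. Let $b_t$ count the bad times before $t$.

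By (12), the conditional expectation of $\Phi_{t+1}$ is always at most $2\Phi_t$. If $t$ is bad, it is at most $2\cdot2^{-6}\Phi_t$. Hence $2^{6b_t-t}\Phi_t$ is a supermartingale. Since $\Phi_m\ge C_1\Delta^2$,
$$\Pr(b_m\ge m/3)\le2^{-m}\frac{\Phi_0}{C_1\Delta^2}\le2n^{60}2^{-m}\le n^{-10}.$$
Outside this event, more than half of the list lies within $C\Delta$ of $M$. ∎

### 6.2 Forgetting the samples

For $\sigma>0$, draw independent standard Gaussian matrices $G\in\mathbb R^{n_2\times r}$, $\Xi_1\in\mathbb R^{n_1\times r}$ and $\Xi_2\in\mathbb R^{r\times n_2}$. Let $U$ be the Gram–Schmidt basis of the columns of $XG+\sigma\Xi_1$, and define
$$\operatorname{Blur}_\sigma(X)=\operatorname{Round}\big(U(U^\top X+\sigma\Xi_2)\big).$$
For admissible $X$, this costs $O(nr^2)$.

**Lemma 9.**

(a) For fixed $X$, the laws of $\operatorname{Blur}_\sigma(X)$ and $\operatorname{Blur}_\sigma(M)$ are within total variation distance $\sqrt n\,\|X-M\|/\sigma$.

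(b) $\|\operatorname{Blur}_\sigma(M)-M\|\le n^{10}\sigma$ with probability at least $1-n^{-6}$.

*Proof.* (a) The output is a function of the triple $(G,\ XG+\sigma\Xi_1,\ U^\top X+\sigma\Xi_2)$. By the chain rule, the Kullback–Leibler divergence between its laws under $X$ and $M$ is
$$\frac{\mathbb E\|(X-M)G\|^2+\mathbb E\|U^\top(X-M)\|^2}{2\sigma^2}\le\frac{(r+1)\|X-M\|^2}{2\sigma^2}.$$
Apply Pinsker's inequality.

(b) Choose $V\in\mathbb R^{n_2\times r}$ with orthonormal columns and $M=MVV^\top$. Then $M=MG(V^\top G)^{-1}V^\top$, so
$$(I-UU^\top)M=-\sigma(I-UU^\top)\,\Xi_1(V^\top G)^{-1}V^\top.$$
The matrix $V^\top G$ is a square standard Gaussian matrix. Each row of its inverse has norm distributed as $1/|g|$, where $g\sim\mathcal N(0,1)$. Hence $\|(V^\top G)^{-1}\|\le n^{8.5}$, except with probability $n^{-7}$. Also $\|\Xi_1\|,\|\Xi_2\|\le n$, except with probability $e^{-cn}$. By Lemma 3, the error is then at most $72(n^{9.5}+n)\sigma\le n^{10}\sigma$. ∎

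### 6.3 Validation

For a batch $\Omega'$ of rate $q=2000\,\alpha\log n$, put $v(X)=\|(A-X)|_{\Omega'}\|$. Clearly $v(X)\le\|X-M\|+\|N\|$.

**Lemma 10.** For fixed admissible $X$, we have $\|X-M\|\le n(v(X)+\|N\|)$ with probability at least $1-n^{-10}$.

*Proof.* Let $D=M-X$, and let $P_*$ project onto the column space of $M$. The columns of $P_*D$ lie in that space. The rows of $(I-P_*)D=-(I-P_*)X$ lie in the row space of $X$. So $|D_{ij}|\le5\sqrt\alpha\|D\|$ for all $i,j$.

By Chernoff's bound, $\|D|_{\Omega'}\|^2\ge q\|D\|^2/2$, except with probability $e^{-q/(200\alpha)}=n^{-10}$. Finally, $\|D|_{\Omega'}\|\le v(X)+\|N\|$ and $q\ge2/n$. ∎

### 6.4 Proof of Theorem 1(a)

Let $\bar j=\lceil\log(1/\varepsilon)/\log n\rceil+10$. Since $\varepsilon\ge2^{-n}$, we have $\bar j\le n$. The algorithm is as follows.

1. Compute $v_0=v(0)$ on one validation batch. Put $X^{(0)}=0$ and $\Delta_j=2n^{1-j}v_0$.
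2. If $v_0>0$, compute
$$X^{(j+1)}=\operatorname{Cycle}\big(\operatorname{Blur}_{n^7\Delta_j}(X^{(j)})\big),\qquad j=0,\dots,\bar j-1.$$
All these cycles use **the same** $m$ batches, with fresh internal randomness.
3. Let $X^\circ$ be the candidate $X^{(j)}$ that minimizes $v$ on a second validation batch.
4. Return $\bar X=\operatorname{Cycle}(X^\circ)$, computed on $m$ new batches.

The total sampling rate is $O(\alpha\log n)$. There are $O(\log(1/\varepsilon)+\log n)$ calls to Step, which gives the stated running time. If $M=N=0$, the output is zero, so assume otherwise.

Condition on the first validation batch. By Lemma 10, we may assume that
$$\|M\|\le n(v_0+\|N\|),\qquad v_0\le\|M\|+\|N\|.$$
We claim that, except with probability $3n^{-5}$,
$$\min_j\|X^{(j)}-M\|\le n^2\|N\|+\Delta_{\bar j}.\tag{13}$$
If $v_0\le\|N\|$, then $X^{(0)}$ satisfies this bound. So assume $v_0>\|N\|$. Let $\mathcal F_j$ be the event $\|X^{(j)}-M\|\le\Delta_j$. Then $\mathcal F_0$ holds, and $\Delta_0\ge n\|N\|$.

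Fix $j<\bar j$ with $\Delta_{j+1}\ge n\|N\|$, and put $\sigma=n^7\Delta_j$. Let $X^*$ be a copy of $\operatorname{Blur}_\sigma(M)$ that is independent of everything else.

Condition on the $m$ batches and on the whole computation up to $X^{(j)}$. On $\mathcal F_j$, Lemma 9(a) shows that the conditional law of $\operatorname{Blur}_\sigma(X^{(j)})$ is within $n^{-6}$ of the law of $X^*$. Applying Cycle with the given batches cannot increase this distance. Taking expectations,
$$\Pr(\mathcal F_j\setminus\mathcal F_{j+1})\le n^{-6}+\Pr\big(\|\operatorname{Cycle}(X^*)-M\|>\Delta_{j+1}\big).$$

By Lemma 9(b), $\|X^*-M\|\le n^{17}\Delta_j$, except with probability $n^{-6}$. Since $X^*$ is independent of the batches, Lemma 8 applies with $\Delta=\Delta_{j+1}/n$. It gives error at most $C\Delta_{j+1}/n\le\Delta_{j+1}$. Hence
$$\Pr(\mathcal F_j\setminus\mathcal F_{j+1})\le3n^{-6}.$$

Now take the last $j\le\bar j$ with $\Delta_j\ge n\|N\|$. By a union bound, $\mathcal F_j$ holds except with probability $3n^{-5}$. Either $j=\bar j$ or $\Delta_j<n^2\|N\|$. This proves (13).

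Put
$$\Delta_*=\|N\|+\varepsilon\|M\|/n.$$
We have $\Delta_{\bar j}\le2n^{-9}\varepsilon(\|M\|+\|N\|)\le\Delta_*$. The candidates are independent of the second validation batch. So Lemma 10 and (13) give, except with further probability $(n+1)n^{-10}$,
$$\|X^\circ-M\|\le n\Big(\min_j\|X^{(j)}-M\|+2\|N\|\Big)\le n^4\Delta_*.$$
Lemma 8, applied to the new batches, now gives
$$\|\bar X-M\|\le C\Delta_*\le C\|N\|+\varepsilon\|M\|.\tag{14}$$
The total failure probability, including the coupling with the real algorithm, is at most $n^{-4}$. ∎

### 6.5 Proof of Theorem 1(b)

Run part (a), and condition on an output with $\|\bar X-M\|\le C\Delta_*$. Let $\gamma=c\eta$ and $m'=\lceil100\gamma^{-1}\log n\rceil$. On $m'$ new batches, compute independent copies $F_1,\dots,F_{m'}$ of $\operatorname{Update}_\gamma(\bar X)$. Let $\hat X$ be the average of those copies that lie in the core of this list.

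This adds sampling rate $O(\eta^{-9}\alpha\log n)$. The rank and time bounds follow from the cost analysis in §5.

By Proposition 7 and (9),
$$\mathbb E\psi(F_i)\le C\gamma\Delta_*^2,\qquad\mathbb E\|F_i-M\|^2\le C\Delta_*^2.$$
So each $F_i$ lies within $C\Delta_*$ of $M$ with probability at least $0.9$. By Hoeffding's inequality, more than half of them do, except with probability $n^{-10}$. In that case every $F_i$ in the core has $\psi(F_i)\le C_2\Delta_*^2$, for an absolute constant $C_2$.

Chernoff's bound for independent bounded variables gives, except with probability $n^{-10}$,
$$\sum_i\min\{\psi(F_i),C_2\Delta_*^2\}\le C(\gamma m'+\log n)\Delta_*^2\le C\gamma m'\Delta_*^2 .$$
The core contains more than $m'/2$ copies, and $\psi$ is convex. Hence $\psi(\hat X)\le C\gamma\Delta_*^2$. By (9), if the constant in $\gamma=c\eta$ is small enough,
$$\|\hat X-M\|^2+\|\hat X-A\|^2\le\|N\|^2+C\gamma\Delta_*^2\le(1+\eta)\|N\|^2+\varepsilon^2\|M\|^2.\qquad∎$$
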